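# Intertwining algebras and the number of cuspidal representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive $p$-adic group with compact centre. We give an exact formula for the number of irreducible supercuspidal representations of $G$ of bounded level, and deduce that the generating series of these numbers is a rational function. Nothing is assumed about $p$ or about the ramification of $G$. The proof rests on the intertwining algebras of non-connected groups.

**Résumé.** Soit $G$ un groupe réductif $p$-adique connexe à centre compact. Nous donnons une formule exacte pour le nombre de ses représentations irréductibles cuspidales de niveau borné, et nous montrons que la série génératrice de ces nombres est rationnelle, sans hypothèse sur $p$.

---

Throughout, $F$ is a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and a residue field of $q$ elements. Representations are smooth and complex, and cuspidal means supercuspidal. Algebraic groups over $F$ are written in bold type, and their groups of $F$-points in italics.

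Let $\mathbf G$ be connected and reductive. Bernstein's decomposition [BD] splits the representation theory of $G$ into two problems. The first is to find the cuspidal representations of its Levi subgroups. The second is to determine the intertwining algebra attached to each of them. Heiermann solved the second problem for classical groups [H2] and expressed the answer through Langlands parameters [H1]. Solleveld [S2] treated the representations of finite length of all groups. Here we use intertwining algebras to answer a question that belongs to the first problem: how many cuspidal representations are there?

For a point $x$ of the building and a large integer $e$, put
$$K_x^e=\exp(\varpi^e\mathfrak g_{x,0+}).$$
An irreducible representation has *level $\le e$* if it has a non-zero $K_x^e$-fixed vector for some $x$. If $\mathbf G$ splits over a tame extension, this says that its depth is at most $e$. When the centre of $G$ is compact, the number $c_G(e)$ of irreducible cuspidal representations of level $\le e$ is finite.

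We shall express $c_G(e)$ as a finite alternating sum of volumes of sets of almost commuting pairs. It follows that
$$\sum_e c_G(e)\,t^e\quad\text{is a rational function of } t,$$
with denominator a product of factors $1-q^at^b$.

For $\mathrm{GL}_n$, the count is part of Henniart's numerical correspondence [He]. For anisotropic $G$, the number $c_G(e)$ is the class number of a finite quotient, and rationality theorems for such class numbers are due to du Sautoy [dS]. For tame groups and large $p$, all cuspidal representations are known by Yu and Fintzen [Y, F], and the recent preprints [T1, T2] announce a construction for every $p$. Lapid and Shusterman [LS] study the Plancherel mass of the cuspidal spectrum. As far as I know, neither an exact count nor rationality was known for general $G$. We use no construction of cuspidal representations.

The proof has three steps.

- Harmonic analysis computes the dimension of the space of *elliptic* characters of level $\le e$. This follows Kazhdan [K], Schneider–Stuhler [SS] and Bezrukavnikov [Be].
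- The non-cuspidal elliptic characters must then be removed. Their number is controlled by intertwining algebras whose parameters we do not compute. But it does not depend on those parameters, a phenomenon found by Reeder [R] in the Iwahori block. It equals a cuspidal count for the normalizers of the proper Levi subgroups.
- These normalizers are not connected, so we treat non-connected groups from the start and argue by induction. The resulting sum over chains is modelled on the Knörr–Robinson form of Alperin's conjecture [KnR].

The method does not count the discrete series, since their number does depend on the parameters. No comparison with the number of Langlands parameters is made.

Section **1** concerns levels, sections **2** and **3** the intertwining algebras, and section **4** the elliptic characters. The main theorem is in section **5**, where the notation is recalled.

&nbsp;

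**1.** From now on, $\mathbf N$ is a linear algebraic group over $F$ whose identity component $\mathbf G$ is reductive. There is no condition on the centre. The group $N$ is unimodular, and $G$ has finite index in it.

**1.1** Let $\mathcal B_0$ be the reduced building of $G$, on which $N$ acts. The Moy–Prasad lattice $\mathfrak g_{x,0+}$ depends only on the facet of $x$, and its formation is $N$-equivariant. If $x$ lies in the apartment of a maximal split torus $S_0$, then
$$\mathfrak g_{x,0+}=\mathfrak z_{0+}\oplus\bigoplus_a\mathfrak g_{a,x}.\tag{1}$$
Here $\mathfrak z_{0+}$ is a lattice in the Lie algebra of the centralizer of $S_0$, independent of $x$. For a root $a$, the lattice $\mathfrak g_{a,x}$ is the union of the lattices attached to the affine roots $\psi$ of gradient $a$ with $\psi(x)>0$. If $M$ is a Levi subgroup containing $S_0$, then $\mathfrak g_{x,0+}\cap\mathfrak m=\mathfrak m_{x,0+}$. See [MP, KP].

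There are finitely many orbits of facets. By the inverse function theorem, there is therefore an $e_0$ such that the following holds for all $e\ge e_0$ and all $x$.

- $K_x^e$ is a compact open subgroup of $G$.
- It is the product, in any order, of the exponentials of $\varpi^e$ times the summands in (1).
- It fixes every chamber whose closure contains $x$.

We take $e_0$ large enough for all Levi subgroups as well. Until section **5** we fix $e\ge e_0$ and write $K_x$ for $K_x^e$.

**1.2 Lemma:** *(i) The groups $K_x$ attached to the vertices of a facet $\tau$ normalize each other, and their product is $K_\tau$.*

*(ii) If a vertex $z$ lies in every apartment containing the vertices $x$ and $y$, then $K_z\subset K_xK_y$.*

*Proof:* The first assertion of (i) holds because each of these groups fixes all the vertices of $\tau$. An affine root is positive on $\tau$ if and only if it is positive at one of its vertices. This gives the second assertion.

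In (ii), an affine root that is positive at $z$ is positive at $x$ or at $y$, because a half-apartment is an intersection of apartments. So each factor of $K_z$ lies in $K_x$ or in $K_y$. Write those that lie in $K_x$ first. $\square$

**1.3 Proposition:** *An irreducible representation of $G$ has level $\le e$ if and only if its cuspidal support has level $\le e$.*

*Proof:* The argument is that of [MP]. Write $\pi\subset i_P^G\sigma$, with $\sigma$ cuspidal on $M$. For $x$ in an apartment of $M$, the group $K_x$ has an Iwahori factorization, and $K_x\cap M$ is the corresponding group for $M$. If $\sigma^{K_x\cap M}\ne0$, then $\pi^{K_x}\neq0$ by Jacquet's lemma.

Conversely, let $\varphi\in\pi$ be non-zero and fixed by $K_x$. After a translation we have $\varphi(1)\ne0$. After a further translation by an element of $P$, the point $x$ lies in an apartment of $M$. Then $\varphi(1)$ is fixed by $K_x\cap M$. $\square$

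A representation of $N$ of finite length has level $\le e$ if all the irreducible subquotients of its restriction to $G$ do.

**1.4** The group $G$ acts by translations on the real vector space $\mathfrak a_G$ attached to its split centre. This extends to an affine action of $N$, since $N/G$ is finite. Choose an invariant decomposition of $\mathfrak a_G$ into convex polytopes, for instance the Voronoi decomposition of an orbit.

Then $\mathcal B=\mathcal B_0\times\mathfrak a_G$ is a cell complex with finitely many $N$-orbits of cells. The stabilizer $N_\tau$ of a cell $\tau$ is compact and open. Let $\epsilon_\tau$ be its orientation character, and let $K_\tau$ be the group attached to the image of $\tau$ in $\mathcal B_0$.

By **1.2**, the idempotents of the groups $K_x$ form a consistent system in the sense of Meyer and Solleveld. Their theorem [MS, 2.4], which extends [SS], says the following. Let $V$ be a representation and $\mathcal X\subset\mathcal B_0$ a combinatorially convex subcomplex. Then the chain complex of $\mathcal X$ with coefficients $V^{K_\tau}$ is a resolution of $\sum_{x\in\mathcal X}V^{K_x}$.

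Take $\mathcal X=\mathcal B_0$ and tensor with the chain complex of $\mathfrak a_G$. A representation $\pi$ of $N$ of finite length and level $\le e$ then has a projective resolution with terms
$$\bigoplus_{\tau\in N\backslash\mathcal B,\ \dim\tau=i}\operatorname{ind}_{N_\tau}^N(\pi^{K_\tau}\otimes\epsilon_\tau).\tag{2}$$

Put
$$EP(\pi,\pi')=\sum_i(-1)^i\dim\operatorname{Ext}^i_N(\pi,\pi').$$
We define two numbers.

- $\operatorname{ell}_N(e)$ is the rank of $EP$ on the Grothendieck group of representations of finite length and level $\le e$.
- $\operatorname{cusp}_N(e)$ is its rank on the subgroup generated by those whose restriction to $G$ is cuspidal.

If $N=G$ has compact centre, cuspidal representations are projective, so $\operatorname{cusp}_G(e)=c_G(e)$.

&nbsp;

**2.** In this section and the next, we fix a parabolic subgroup $P=MU$ of $G$ and a *unitary* irreducible cuspidal representation $(\sigma,E)$ of $M$. We follow the method of [H2] and [S2]. Two points need attention: $\mathbf N$ is not connected, and the $2$-cocycle must be identified.

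Put $\mathfrak a^*=X^*(\mathbf M)_F\otimes\mathbb R$, $\mathfrak t=\mathfrak a^*\otimes\mathbb C$ and $S=\mathbb C[\mathfrak t]$. For $\lambda\in\mathfrak t$, let $\sigma_\lambda$ be the corresponding unramified twist, and put
$$I(\lambda)=\operatorname{Ind}_G^N i_P^G\sigma_\lambda .$$
A function of $\lambda$, or a family of operators, is called *regular* if it is holomorphic near $\mathfrak a^*$. It is a *unit* if it also has a regular inverse.

**2.1** Let $N(M)$ be the normalizer of $M$ in $N$, and put
$$W=\{n\in N(M): n\sigma\simeq\sigma\}/M.$$
This finite group acts on $\mathfrak t$, perhaps not faithfully. For $w\in W$, choose a representative $n_w$ and an automorphism $A_w$ of $E$ with $A_w\sigma(n_w^{-1}mn_w)=\sigma(m)A_w$. Then
$$A_wA_{w'}=\natural(w,w')\,\sigma(n_wn_{w'}n_{ww'}^{-1})A_{ww'}$$
for a $2$-cocycle $\natural$. This is the cocycle of Clifford theory, which also appears in the theory of $R$-groups [A]. *The triple $(W,\mathfrak t,\natural)$ depends only on $N(M)$ and $\sigma$.*

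Let $\Sigma$ be the set of reduced roots of the split centre of $M$, and $\Sigma^+$ the subset defined by $P$. Put $\Sigma(w)=\{\alpha\in\Sigma^+:w\alpha\notin\Sigma^+\}$. The integral
$$(J_w\varphi)(g)=A_w\int_{(U\cap n_wUn_w^{-1})\backslash U}\varphi(n_w^{-1}ug)\,du$$
defines, by meromorphic continuation, operators $J_w:I(\lambda)\to I(w\lambda)$. Up to a left translation, $J_w$ is the composite of the rank one operators attached to the roots in $\Sigma(w)$.

For $\alpha\in\Sigma$, let $M_\alpha$ be the corresponding Levi subgroup. Let $\alpha^\vee\in S$ be the linear form that vanishes on the characters of $M_\alpha$ and takes the value $2$ at $\alpha$. Let $j_\alpha=j_{-\alpha}$ be the composite of the two opposite rank one operators. It is a scalar function of $\alpha^\vee$, positive on the imaginary axis away from its poles. By [W, IV.3] we have, up to a positive constant,
$$J_wJ_{w'}=\natural(w,w')\,J_{ww'}\prod_{\alpha\in\Sigma(w')\setminus\Sigma(ww')}j_\alpha.\tag{3}$$

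**2.2** Let $\Sigma_0$ be the set of $\alpha$ such that $j_\alpha$ has a pole at $0$. We need the following results of Harish-Chandra and Silberger ([Si]; see also [H2, §1]).

(a) If $\alpha\notin\Sigma_0$, then $j_\alpha$ and the rank one operators are units. We put $k_\alpha=0$.

(b) Let $\alpha\in\Sigma_0$. Then $W$ contains a reflection $s_\alpha$ represented in $M_\alpha$, and $\sigma$ induces irreducibly to $M_\alpha$. On the real axis, the only singularity of the rank one operator is a simple pole at $\alpha^\vee=0$. On that axis, $j_\alpha$ has a double pole at $0$, simple zeros at $\pm k_\alpha$ for some $k_\alpha>0$, and no other zero or pole.

The set $\Sigma_0$ is a root system. Both $\Sigma_0$ and $k$ are $W$-invariant. So $W=W_0\rtimes\Gamma$, where $W_0$ is the Weyl group of $\Sigma_0$ and $\Gamma$ is the stabilizer of $\Sigma_0\cap\Sigma^+$. Put $c_\alpha=1+k_\alpha/\alpha^\vee$.

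**2.3 Proposition:** *There are scalar units $v_w$ such that the operators*
$$R_w=J_w\,v_w\prod_{\alpha\in\Sigma(w)}c_\alpha^{-1}$$
*have the following properties.*

*(i) $R_wR_{w'}=\eta(w,w')R_{ww'}$, where the cocycle $\eta$ is inflated from $\Gamma$ and is cohomologous to $\natural$.*

*(ii) If $\alpha$ is a simple root of $\Sigma_0$, then $R_{s_\alpha}$ is holomorphic near the wall $\{\alpha^\vee=0\}$ of $\mathfrak a^*$, and is the identity on that wall.*

*Proof:* By **2.2**, $j_\alpha=u_\alpha c_\alpha c_{-\alpha}$, where $u_\alpha$ is a holomorphic function of $\alpha^\vee$ with no zero in a strip around the real axis. The product $c_\alpha c_{-\alpha}$ is positive on the imaginary axis, so $u_\alpha(0)>0$. Take the square root of $u_\alpha$ that is positive at $0$, and put $r_\alpha=u_\alpha^{1/2}c_\alpha$.

Then $r_\alpha r_{-\alpha}=j_\alpha$, and $W$ permutes the $r_\alpha$ up to positive constants. By (3), the operators $R_w=J_w\prod_{\alpha\in\Sigma(w)}r_\alpha^{-1}$ multiply according to the product of $\natural$ and a constant cocycle with positive values. The latter is a coboundary, since $W$ is finite. It remains to rescale the $R_w$ by constants.

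Let $\alpha$ be simple in $\Sigma_0$. Then $\Sigma(s_\alpha)\cap\Sigma_0=\{\alpha\}$, so $R_{s_\alpha}$ is holomorphic near the wall. Choose a parabolic subgroup $P'$ with Levi factor $M$ which defines the same positive system in $\Sigma_0$ as $P$, and for which $\alpha$ is simple in $\Sigma$. By (a), the standard operator from $P$ to $P'$ is a unit. It conjugates $R_{s_\alpha}$ into a unit multiple of the analogous operator for $P'$, which is induced from $M_\alpha$. By (b), $R_{s_\alpha}$ is therefore scalar on the wall. This scalar is constant, because its square is. We rescale it to be $1$.

A product of these $R_{s_\alpha}$ that corresponds to a relation in $W_0$ is a constant, and its value at $\lambda=0$ is $1$. So they extend to a homomorphism $w\mapsto R_w$ on $W_0$. For $r\in\Gamma$ the operator $R_r$ is a unit, and (ii) forces $R_rR_{s_\alpha}R_r^{-1}=R_{s_{r\alpha}}$. Putting $R_{wr}=R_wR_r$ for $w\in W_0$ gives (i). $\square$

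**2.4** For a simple root $\alpha$ of $\Sigma_0$, put
$$T_{s_\alpha}=R_{s_\alpha}+(R_{s_\alpha}-1)\frac{k_\alpha}{\alpha^\vee}=R_{s_\alpha}c_\alpha-\frac{k_\alpha}{\alpha^\vee}.$$
The first expression has no pole on the wall, and the second has none elsewhere on $\mathfrak a^*$. So $T_{s_\alpha}$ is regular. For $r\in\Gamma$, put $T_r=R_r$.

These are the usual formulas for a graded Hecke algebra [L, §5]. The $T_{s_\alpha}$ satisfy the Coxeter relations, and
$$fT_{s_\alpha}-T_{s_\alpha}s_\alpha(f)=-k_\alpha\,\frac{f-s_\alpha(f)}{\alpha^\vee}\qquad(f\in S).$$
Let $\mathbb H_0$ be the graded Hecke algebra with these relations, and put $\mathbb H=\mathbb H_0\rtimes\mathbb C[\Gamma,\eta]$. The algebra $\mathbb H$ has an $S$-basis $(T_w)_{w\in W}$, whose $\mathbb C$-span is isomorphic to $\mathbb C[W,\natural]$.

Let $d(w)$ be the dimension of the cell $P\backslash Pn_wP$. We claim that
$$T_w=(\text{unit})\cdot J_w+\sum_{d(w')<d(w)}f_{w'}J_{w'},\tag{4}$$
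with meromorphic coefficients $f_{w'}$.

Write $w=w_0r$ with $w_0\in W_0$ and $r\in\Gamma$, and expand a reduced expression of $w_0$. The leading term is $R_w\prod_{\alpha\in\Sigma(w)}c_\alpha$, a unit multiple of $J_w$. The other terms involve elements $w_0'r$ with $w_0'<w_0$ in the Bruhat order.

Now $d(w)$ counts the root hyperplanes between the chamber $C$ of $P$ and $wC$, each with its multiplicity. Suppose that the hyperplane of some $\beta\in\Sigma_0$ is among them. Reflecting the part of a generic segment from $C$ to $wC$ that lies beyond this hyperplane gives $d(s_\beta w)<d(w)$. Hence $d(w_0'r)<d(w_0r)$, which proves (4).

&nbsp;

**3.** Let $\Omega\subset\mathfrak a^*$ be a $W$-orbit. Let $\mathcal C_\Omega$ be the category of representations of $N$ of finite length whose irreducible $G$-subquotients have cuspidal support $N$-conjugate to $(M,\sigma_\nu)$, with $\nu\in\Omega$.

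**3.1** Let $\hat S$ be the completion of $S$ along $\Omega$, and $\mathfrak r$ its radical. Let $\hat I$ be the representation induced from $E\otimes\hat S$, that is, the formal completion of the family $I(\lambda)$ along $\Omega$. For $\pi\in\mathcal C_\Omega$, second adjointness gives
$$\mathbb V(\pi):=\varinjlim_k\operatorname{Hom}_N(\hat I/\mathfrak r^k\hat I,\pi)=\varinjlim_k\operatorname{Hom}_M(E\otimes\hat S/\mathfrak r^k,\ r_{\bar P}\pi).$$
By the structure of cuspidal blocks [BD], the functor $Y\mapsto E\otimes Y$ identifies $\hat S$-modules of finite length with the representations of $M$ of finite length whose constituents are among the $\sigma_\nu$, $\nu\in\Omega$. So $\mathbb V$ is exact, and $\dim\mathbb V(\pi)$ is the total multiplicity of these $\sigma_\nu$ in $r_{\bar P}\pi$.

The functor $\mathbb V$ is also faithful. Indeed, an irreducible $\pi\in\mathcal C_\Omega$ is a quotient of $\operatorname{Ind}_G^Ni_{P'}^G\sigma_\nu$ for some parabolic subgroup $P'$ with Levi factor $M$ and some $\nu\in\Omega$. After conjugation by an element of $W_0$, the groups $P'$ and $P$ define the same positive system in $\Sigma_0$. By **2.2** (a), $\pi$ is then a quotient of some $I(\nu')$ with $\nu'\in\Omega$.

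Thus $\hat I$ is a projective pro-generator. The category $\mathcal C_\Omega$ is equivalent to that of finite-dimensional continuous right modules over the intertwining algebra
$$\hat{\mathcal A}=\varprojlim_k\mathbb V(\hat I/\mathfrak r^k\hat I),$$
which is the algebra of continuous endomorphisms of $\hat I$.

**3.2 Theorem:** *The operators $T_w$, $w\in W$, form an $\hat S$-basis of $\hat{\mathcal A}$. Hence $\mathcal C_\Omega$ is equivalent to the category of finite-dimensional right $\mathbb H$-modules with $S$-weights in $\Omega$. This equivalence preserves $\operatorname{Ext}$ groups.*

For connected $\mathbf N$, such an equivalence is due to Solleveld [S2].

*Proof:* By the geometric lemma, the constituents of $r_{\bar P}I(\nu)$ are the $n(\sigma_\nu)$ with $n\in N(M)/M$. Since $\sigma$ is unitary and $\nu$ is real, such a constituent is a real twist of $\sigma$ exactly when $n\in W$. So $\dim\mathbb V(I(\nu))=|W|$ for $\nu\in\Omega$. By exactness, $\hat{\mathcal A}$ is free of rank $|W|$ over $\hat S$.

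Consider a sum $a=\sum f_wJ_w$ with coefficients in the total ring of fractions of $\hat S$, not all zero. Choose $w$ with $f_w\neq0$ and $d(w)$ maximal. The point $n_w^{-1}$ does not lie on the boundary of $Pn_w^{-1}P$. Nor does it lie in the closure of $Pn_{w'}^{-1}P$ for any other $w'$ with $f_{w'}\ne0$.

Fix $v\in E$, $v\neq 0$. For a small enough compact open subgroup $H$, let $\varphi\in\hat I$ be supported on $Pn_w^{-1}H$ and equal to $v$ on $n_w^{-1}H$. Then $(J_{w'}\varphi)(1)=0$ for the other $w'$, while $(J_w\varphi)(1)$ is a positive multiple of $A_wv$. So $(a\varphi)(1)$ is a positive multiple of $f_wA_wv$.

This shows first that the $J_w$ are linearly independent. By the rank count, every $a\in\hat{\mathcal A}$ is a sum of the above form. It shows next that $f_w\in\hat S$ when $a\in\hat{\mathcal A}$. The $T_w$ lie in $\hat{\mathcal A}$, because they are regular. By (4), we can subtract from $a$ an $\hat S$-multiple of $T_w$ so as to remove the term in $J_w$, changing only terms with smaller $d$. Induction proves the first assertion. Thus $\hat{\mathcal A}$ is the completion of $\mathbb H$ at $\Omega$.

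Finally, the algebra $\mathbb H$ and the Hecke algebras of $N$ are finite over noetherian central subalgebras. By the Artin–Rees lemma, injective hulls of modules of finite length are locally of finite length. So on both sides the $\operatorname{Ext}$ groups depend only on the categories of modules of finite length. $\square$

**3.3** Call a finite-dimensional $\mathbb H$-module *real* if its $S$-weights lie in $\mathfrak a^*$.

**Lemma:** *The restrictions of the real $\mathbb H$-modules span the rational Grothendieck group of $\mathbb C[W,\natural]$.*

*Proof:* We use the following theorem of Solleveld [S1, 6.5]. Consider a graded Hecke algebra with real parameters, extended by a finite group of automorphisms of $\mathfrak a^*$ that preserve the simple roots and the parameters. Then its irreducible tempered modules with real central character restrict to a basis of the rational Grothendieck group of the extended Weyl group.

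Let $r\in\Gamma$. The cocycle is trivial on the cyclic group $\langle r\rangle$, so we may rescale $T_r$ to obtain a subalgebra $\mathbb H_0\rtimes\langle r\rangle$ of $\mathbb H$. Apply the theorem to the image of $\langle r\rangle$ in $\mathrm{GL}(\mathfrak a^*)$, then inflate the modules and twist them by the characters of $\langle r\rangle$. This proves the lemma for $\mathbb H_0\rtimes\langle r\rangle$.

Induction from this subalgebra to $\mathbb H$ preserves real modules. On restrictions, it is induction from $W_0\rtimes\langle r\rangle$ to $W$. These subgroups cover $W$, so the modules induced from them span the rational Grothendieck group, by Frobenius reciprocity. $\square$

**3.4** On the Grothendieck group of $\mathbb C[W,\natural]$, define
$$\langle X,Y\rangle=\sum_i(-1)^i\dim\operatorname{Hom}(X\otimes\Lambda^i\mathfrak t^*,Y)=\frac1{|W|}\sum_{w\in W}\det(1-w\mid\mathfrak t)\operatorname{tr}(T_w^{-1},X)\operatorname{tr}(T_w,Y).$$
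Let $\rho(M,\sigma)$ be the rank of this form. It depends only on $(W,\mathfrak t,\natural)$.

**Proposition:** *The rank of $EP$ on the Grothendieck group of $\bigoplus_\Omega\mathcal C_\Omega$ is $\rho(M,\sigma)$.*

*Proof:* Filter $\mathbb H$ by the degree in $S$. The associated graded algebra is $S\rtimes\mathbb C[W,\natural]$. Give a finite-dimensional module $X$ the trivial filtration. Since $\mathbb C[W,\natural]$ is semisimple, the Koszul resolution of $\operatorname{gr}X$ lifts to a projective resolution of $X$ with terms
$$(X\otimes\Lambda^i\mathfrak t^*)\otimes_{\mathbb C[W,\natural]}\mathbb H .$$
So the Euler–Poincaré pairing of $\mathbb H$ is the pull-back of $\langle\ ,\ \rangle$ under restriction. We conclude by **3.2** and **3.3**. $\square$

**3.5 Corollary:** *The number $\operatorname{ell}_N(e)$ is finite, and*
$$\operatorname{ell}_N(e)=\sum_M\operatorname{cusp}_{N(M)}(e),$$
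*where $M$ runs over the Levi subgroups of $G$ up to $N$-conjugacy.*

*Proof:* An irreducible cuspidal representation is a real twist of a unique unitary one. Representations with non-conjugate cuspidal supports have no extensions between them. By **1.3** and **3.4**,
$$\operatorname{ell}_N(e)=\sum_{(M,\sigma)}\rho(M,\sigma),$$
the sum being over the $N$-classes of pairs with $\sigma$ unitary cuspidal of level $\le e$.

These $\sigma$ lie in finitely many inertial classes. A term vanishes unless $\sigma$ is fixed by an element of $N(M)/M$ that fixes no non-zero vector of $\mathfrak t$. Such an element fixes only finitely many points of each inertial class. So the sum is finite.

The group $N(M)$ is again of the type considered in **1**, with identity component $\mathbf M$. Apply **3.4** to it. By **2.1** the numbers $\rho(M,\sigma)$ do not change, so the terms with a given $M$ add up to $\operatorname{cusp}_{N(M)}(e)$. $\square$

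&nbsp;

**4.** We now compute $\operatorname{ell}_N(e)$. Fix a Haar measure on $N$.

**4.1** A semisimple element of $N$ is called *regular* if the identity component of its centralizer is a torus. We call it *elliptic* if this torus is moreover anisotropic. The elliptic elements form an open set $N_{\rm ell}$, possibly empty, on which $N$ acts properly by conjugation. For $\gamma\in N_{\rm ell}$, put
$$O_\gamma(f)=\int_Nf(n^{-1}\gamma n)\,dn .$$
The set $\mathcal E$ of elliptic classes carries a measure such that $\int_{N_{\rm ell}}f=\int_{\mathcal E}O_\gamma(f)\,d\gamma$.

Besides the Weyl integration formula and parabolic descent, we use three theorems in their non-connected form.

(H1) The character $\Theta_\pi$ of a representation of finite length is a locally integrable function, locally constant on the regular set [Cl].

(H2) If $f\in C_c^\infty(N)$ has trace zero in every irreducible representation, then its regular orbital integrals vanish [KR, HL].

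(H3) The orbital integrals of $f\in C_c^\infty(N)$, multiplied by the square root of the Weyl discriminant, are bounded [MW]. By the Weyl integration formula, $\gamma\mapsto O_\gamma(f)$ is then square integrable on $\mathcal E$.

The references state (H2) for one coset of $G$ at a time. To obtain the form above, average $f$ under conjugation by representatives of $N/G$. Then separate the cosets by inducing from the groups $\langle G,n\rangle$ and twisting by the characters of $\langle G,n\rangle/G$.

**4.2 Lemma:** *An elliptic element $\gamma$ stabilizes finitely many cells of $\mathcal B$. If $\pi$ has finite length and level $\le e$, then*
$$\Theta_\pi(\gamma)=\sum_{\gamma\tau=\tau}(-1)^{\dim\tau}\epsilon_\tau(\gamma)\operatorname{tr}(\gamma,\pi^{K_\tau}).$$

*Proof:* The argument is that of [SS, III.4] and [MS, §4]. Finiteness follows from $O_\gamma(1_{N_\tau})<\infty$. The element $\gamma$ is compact, so its fixed set in $\mathcal B$ is non-empty and bounded. In particular, it has exactly one fixed point in $\mathfrak a_G$. The cell of $\mathfrak a_G$ containing that point contributes the sign $(-1)^{\dim}\epsilon(\gamma)=1$. We may therefore work in $\mathcal B_0$.

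Let $C$ be a compact open subgroup containing $\gamma$. Choose an open normal subgroup $H$ of $C$ such that:

- $\Theta_\pi$ is constant on $\gamma H$;
- $H$ fixes a neighbourhood of the fixed set of $\gamma$;
- $H\subset K_\tau$ for every $\gamma$-stable cell $\tau$.

Fixed sets are convex, so all elements of $\gamma H$ stabilize the same cells.

Choose a finite convex subcomplex $\mathcal X$ that contains these cells and satisfies $\pi^H\subset\sum_{x\in\mathcal X}\pi^{K_x}$. We may take it $C$-stable, by intersecting the $C$-translates of a larger one. Apply the Hopf trace formula to $\gamma h$ on the resolution attached to $\mathcal X$ in **1.4**, and average over $h\in H$. One side is $\operatorname{tr}(\gamma,\pi^H)=\Theta_\pi(\gamma)$, and the other is the stated sum. $\square$

**4.3** For $\pi$ of finite length and level $\le e$, put
$$f_\pi=\sum_{\tau\in N\backslash\mathcal B}\frac{(-1)^{\dim\tau}}{\operatorname{vol}N_\tau}\ \epsilon_\tau\cdot\overline{\operatorname{tr}(\,\cdot\,,\pi^{K_\tau})}\cdot1_{N_\tau}.$$
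By (2) and **4.2**, for $\pi'$ of finite length and $\gamma$ elliptic,
$$\Theta_{\pi'}(f_\pi)=EP(\pi,\pi'),\qquad O_\gamma(f_\pi)=\overline{\Theta_\pi(\gamma)}.\tag{5}$$

**Proposition:** *We have $EP(\pi,\pi')=\int_{\mathcal E}\overline{\Theta_\pi(\gamma)}\,\Theta_{\pi'}(\gamma)\,d\gamma$.*

For connected groups, this is the theorem of [SS] and [Be].

*Proof:* By (H1) and (5), it suffices to show that the orbital integral of $f_\pi$ vanishes at every regular element $\gamma$ that is not elliptic.

Let $A\ne1$ be the maximal split torus in the centralizer of $\gamma$. Put $L=Z_G(A)$ and $N_L=\langle L,\gamma\rangle$. A generic cocharacter of $A$ defines a parabolic subgroup $LU_L$ normalized by $\gamma$. Since $A$ is central in $N_L$, this group has a rational character $\chi$ that is non-trivial on $A$.

Let $\xi$ be an irreducible representation of $N_L$. The trace of $f_\pi$ on $\operatorname{Ind}_{N_LU_L}^N(\xi|\chi|^s)$ does not depend on $s$, because $f_\pi$ is supported on compact elements. For generic $s$, the induced representation has no cuspidal support in common with $\pi$, so the trace is zero by (5).

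Thus the constant term of $f_\pi$ on $N_L$ has trace zero in every irreducible representation. By (H2) for $N_L$, its orbital integral at $\gamma$ vanishes. By descent, so does that of $f_\pi$. $\square$

**4.4** For a cell $\tau$, put
$$Y_\tau(e)=\{(x,y)\in(N_\tau\cap N_{\rm ell})\times N:\ x^{-1}y^{-1}xy\in K_\tau^e\}.$$
Its volume is at most $\int_{\mathcal E}O_\gamma(1_{N_\tau})^2d\gamma$, which is finite by (H3).

**Proposition:** *We have*
$$\operatorname{ell}_N(e)=\sum_{\tau\in N\backslash\mathcal B}\frac{(-1)^{\dim\tau}}{\operatorname{vol}N_\tau\,\operatorname{vol}K_\tau^e}\int_{Y_\tau(e)}\epsilon_\tau(x)\,dx\,dy.$$

*Proof:* By **4.3**, $\operatorname{ell}_N(e)$ is the dimension of the subspace of $L^2(\mathcal E)$ spanned by the characters of level $\le e$. Choose an orthonormal basis $(\Phi_i)$ of this subspace, where $\Phi_i$ is the character of a complex combination $\pi_i$ of such representations. Extend $\pi\mapsto f_\pi$ antilinearly. For $\gamma$ elliptic, consider the two functions
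$$h_\gamma=\sum_i\Phi_i(\gamma)f_{\pi_i},\qquad h'_\gamma=\sum_{\gamma\tau=\tau}(-1)^{\dim\tau}\epsilon_\tau(\gamma)\frac{1_{\gamma K_\tau}}{\operatorname{vol}K_\tau}.$$

Let $\pi$ be irreducible. If it has level $\le e$, both functions have trace $\Theta_\pi(\gamma)$ in $\pi$, the first by **4.3** and the second by **4.2**. Otherwise $\pi$ has no $K_\tau$-fixed vector for any $\tau$, and both traces vanish. By (H2) and (5),
$$\sum_i|\Phi_i(\gamma)|^2=O_\gamma(h_\gamma)=O_\gamma(h'_\gamma)=\sum_{\gamma\tau=\tau}(-1)^{\dim\tau}\epsilon_\tau(\gamma)\frac{\operatorname{vol}\{y:y^{-1}\gamma y\in\gamma K_\tau\}}{\operatorname{vol}K_\tau}.$$

Integrate over $\mathcal E$. The left side gives $\operatorname{ell}_N(e)$. On the right, the cells in the orbit of a given $\tau$ contribute the orbital integral at $\gamma$ of the function
$$x\mapsto\frac{(-1)^{\dim\tau}\,1_{N_\tau}(x)\,\epsilon_\tau(x)}{\operatorname{vol}N_\tau\operatorname{vol}K_\tau}\operatorname{vol}\{y:y^{-1}xy\in xK_\tau\}.$$
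This function is integrable on $N_{\rm ell}$, because $Y_\tau(e)$ has finite volume. Its integral is the stated term. $\square$

&nbsp;

**5.** We come to the main result. Recall that $\mathbf N$ is a linear algebraic group over $F$ with reductive identity component $\mathbf G$. The number $\operatorname{cusp}_N(e)$ was defined in **1.4**. If $N=G$ has compact centre, it is the number $c_G(e)$ of irreducible cuspidal representations of level $\le e$.

**5.1** A *chain* of length $|c|=k\ge0$ is a sequence of Levi subgroups
$$c=(G=M_0\supsetneq M_1\supsetneq\dots\supsetneq M_k).$$
There are finitely many chains up to $N$-conjugacy. Let $N^c$ be the simultaneous normalizer of the $M_i$ in $N$. It is the group of points of an algebraic group with identity component $\mathbf M_k$.

The group $N^c$ acts on the cell complex $\mathcal B^c$ of **1.4**. A cell $\tau$ has a stabilizer $N^c_\tau$, an orientation character $\epsilon_\tau$ and congruence subgroups $K_\tau^e\subset M_k$. As in **4.4**, let $Y^c_\tau(e)$ be the set of pairs $(x,y)\in N^c_\tau\times N^c$ such that $x$ is elliptic in $N^c$ and $x^{-1}y^{-1}xy\in K_\tau^e$.

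Call a sequence $a(e)$ *$q$-exponential* if there is an $m\ge1$ with the following property: for every $e_1$ and all large $k$, we have a finite expansion
$$a(e_1+mk)=\sum_iP_i(k)\,q^{a_ik},\qquad P_i\in\mathbb Q[X],\ a_i\in\mathbb Z,$$
with $P_i$ and $a_i$ depending on $e_1$. These sequences form a $\mathbb Q$-algebra. Their generating series are rational functions, with denominators dividing products of factors $1-q^at^b$.

**5.2 Theorem:** *(i) For all $e\ge e_0$,*
$$\operatorname{cusp}_N(e)=\sum_{c}\ \sum_{\tau\in N^c\backslash\mathcal B^c}\frac{(-1)^{|c|+\dim\tau}}{\operatorname{vol}N^c_\tau\,\operatorname{vol}K_\tau^e}\int_{Y^c_\tau(e)}\epsilon_\tau(x)\,dx\,dy,$$
*where $c$ runs over the chains up to $N$-conjugacy.*

*(ii) The sequences $\operatorname{ell}_N(e)$ and $\operatorname{cusp}_N(e)$ are $q$-exponential. In particular, for every connected reductive group $G$ with compact centre, the series $\sum_{e\ge e_0}c_G(e)t^e$ is rational.*

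*(iii) Let $\theta$ be an $F$-automorphism of $\mathbf G$ of finite order that fixes no non-zero vector of $\mathfrak a_G$. Then the number of $\theta$-stable irreducible cuspidal representations of $G$ of level $\le e$ is $q$-exponential.*

*Remark:* If $G$ is compact, there is one chain and one cell. Then (i) says that the class number of $G/K^e$ is the number of its commuting pairs divided by its order.

For $G=\mathrm{PGL}_2(F)$ there are two chains. The chain of length one has $N^c=F^\times\rtimes\mathbb Z/2$. Its two orbits of vertices together contribute minus twice the number of solutions of $u^2=1$ in $\mathcal O_F^\times/K^e$. This is minus the number of characters $\chi$ of $F^\times/K^e$ with $\chi^2=1$. So it removes exactly the twists of the Steinberg representation.

Part (iii) applies, for example, to the self-dual cuspidal representations of $\mathrm{GL}_n(F)$. These are the representations from which the parameters in [H1] are built.

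**5.3 Lemma:** *For every cell $\tau$, the sequence $\int_{Y_\tau(e)}\epsilon_\tau(x)\,dx\,dy$ is $q$-exponential, for the Haar measure defined by an invariant differential form.*

*Proof:* Embed $\mathbf N$ in some $\mathrm{GL}_n$. Choose a lattice $\mathcal L\subset M_n(F)$ with $\mathcal L\cap\mathfrak g=\mathfrak g_{\tau,0+}$. For large $e$, the maps $\exp$ and $\log$ are inverse bijections between $\varpi^e\mathcal L$ and $1+\varpi^e\mathcal L$. Hence
$$K_\tau^e=N\cap(1+\varpi^e\mathcal L).$$

The subsets of $N_\tau$ on which $\epsilon_\tau=\pm1$ are compact and open, so they are semi-algebraic. The set $N_{\rm ell}$ consists of the regular elements with bounded centralizer. This is a first order condition, so $N_{\rm ell}$ is semi-algebraic too. Thus, for $t\ne0$ small, the conditions
$$x\in N_\tau\cap N_{\rm ell},\qquad\epsilon_\tau(x)=\pm1,\qquad y\in N,\qquad x^{-1}y^{-1}xy\in1+t\mathcal L$$
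define two semi-algebraic families of sets of finite volume, with parameter $t$.

We use Denef's integration theorem [D], in the form given by Cluckers [Cu]. Consider the $\mathbb Q$-algebra generated by the functions $\operatorname{val}h$ and $|h|$, with $h$ subanalytic. The theorem says that this algebra is stable under absolutely convergent integration with respect to some of the variables. Working in finitely many semi-algebraic charts of $N\times N$, we see that the two volumes are functions of $t$ in this algebra.

By cell decomposition [Cu], for a subanalytic function $h$ of one variable, $\operatorname{val}h(\varpi^e)$ is an affine function of $e$ on each residue class modulo some integer, once $e$ is large. Putting $t=\varpi^e$ gives the lemma. $\square$

**5.4** *Proof of Theorem* **5.2**: Corollary **3.5** can be written
$$\operatorname{cusp}_N(e)=\operatorname{ell}_N(e)-\sum_{M\ne G}\operatorname{cusp}_{N(M)}(e).$$
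The $N$-classes of chains of positive length correspond to the pairs formed by an $N$-class of proper Levi subgroups $M$ and an $N(M)$-class of chains starting at $M$. Induction on $\dim\mathbf G$ therefore gives
$$\operatorname{cusp}_N(e)=\sum_c(-1)^{|c|}\operatorname{ell}_{N^c}(e).$$
Inserting **4.4** proves (i). The volume of $K_\tau^e$ is a rational constant times $q^{-e\dim\mathbf M_k}$, so (ii) follows from **5.3**.

For (iii), put $\Theta=\langle\theta\rangle$ and $\mathbf N=\mathbf G\rtimes\Theta$. Let $\Theta_{\rm ell}$ be the set of elements of $\Theta$ that fix no non-zero vector of $\mathfrak a_G$. For a subgroup $\Theta'$ that meets $\Theta_{\rm ell}$, let $b_{\Theta'}(e)$ be the number of $\Theta'$-stable irreducible cuspidal representations of level $\le e$. These representations are unitary, and there are finitely many of them.

The stabilizer $\Theta_\sigma$ of a unitary cuspidal $\sigma$ is cyclic, so its cocycle is trivial. By **3.4**, $\rho(G,\sigma)=|\Theta_\sigma\cap\Theta_{\rm ell}|$. Summing over the $\Theta$-orbits gives
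$$\operatorname{cusp}_N(e)=\frac1{|\Theta|}\sum_{w\in\Theta_{\rm ell}}\ \sum_{z\in\Theta}b_{\langle w,z\rangle}(e).$$
Each subgroup $\langle w,z\rangle$ that occurs is generated by an element of $\Theta_{\rm ell}$, and $b_\Theta(e)$ occurs with a positive coefficient. Assertion (iii) follows from (ii) by induction on the order of $\theta$. $\square$

&nbsp;
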